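# Integral local Shimura varieties by Artin approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hedayatzadeh and Partofard state that, for regularly sparse data, the integral local Shimura variety is a smooth formal scheme and the infinite-level space is perfectoid. We give direct proofs of both statements. The proof of the first works for every unramified datum and every prime. It builds the charts from the affine Deligne–Lusztig variety by one application of Artin approximation.

## 1. Results and background

Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $G$ be a reductive group over $\mathbb Z_p$, let $\mu$ be a minuscule cocharacter of $G_W$, and let $b\in G(W[1/p])$.

Let $M$ be the integral local Shimura variety [SW20, 25.1.1]. It is the v-sheaf over $\operatorname{Spd}W$ of $G$-shtukas with one leg, framed by $b$ near infinity. We choose the sign of $\mu$ so that Frobenius lies in $G(B^+_{dR})\mu(\xi)G(B^+_{dR})$ at the leg $\xi=0$. Let $M_\infty$ be the generic fibre at infinite level.

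**Theorem A.** *$M$ is the v-sheaf of a formal scheme that is formally smooth and locally formally of finite type over $W$.*

**Theorem B.** *Suppose $G_{\mathbb Q_p}$ has a faithful representation on which the weights of $\mu$ are nonnegative and not all zero, and the slopes of $b$ lie in $[0,1]$. Then $M_\infty$ is a perfectoid space.*

These contain the main theorems of [HP], Theorems 0.1 and 0.2. There $G=\operatorname{Res}_{\mathbb Z_{p^r}/\mathbb Z_p}G_0$ and $\mu=(\mu_i)_{i\in\mathbb Z/r}\ne1$. Sparseness provides a faithful representation of $G_0$ on which each nontrivial $\mu_i$ has weights in $[0,w_i]$, where $w_i$ is the distance to the next nontrivial component. Thus $\sum w_i=r$. On the underlying $\mathbb Q_p$-representation, the Galois average $\bar\mu$ therefore has weights in $[0,1]$. If $M\neq\emptyset$, Mazur's inequality puts the slopes of $b$ in $[0,1]$ as well.

Theorem B also covers non-sparse data. An example is the basic datum for split $E_6\cdot\mathbb G_m\subset \mathrm{GL}_{27}$, which has slope $2/3$.

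### Previous work and what is new

Representability is due to Rapoport–Zink [RZ] and Scholze–Weinstein [SW20] in the EL and PEL cases. Kim [Ki], Bültel–Pappas [BP], Shen [Sh] and Pappas–Rapoport [PR] treat Hodge and abelian type. Bartling [Ba] and Ito [It] represent the completions of $M$ at closed points beyond abelian type.

Bartling–Hoff [BH] treat nilpotent $\mathrm{GL}_n$-displays by Artin's representability criterion. Gardner–Madapusi [GM] announce a general construction by Lee and Madapusi, based on their derived theory of prismatic $F$-gauges. I have not seen that manuscript and claim no priority for the statement of Theorem A.

The contribution here is the proof, chiefly the chart construction in §4. It uses no $p$-divisible groups, no functor Flex, no prismatic site or derived geometry, and no previously known case of Theorem A, even at closed points.

Several ideas are borrowed and reproved:

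- The deformation theory in §2 follows Zink [Zi] and [BP].
- The comparison in §3 is a variant of that in [Ba].
- The use of truncations, and the idea of reducing to the nilpotent case, appear in [BH].
- Section 7 adapts the argument of Scholze–Weinstein [SW13].

### The global statements of [HP]

The embedding into a Siegel variety of neat level announced in [HP] cannot exist for their $E_7$ examples. At neat level, the components of these varieties are compact quotients of the irreducible rank-three domain of type $E_7$. By Mok's rigidity theorem [Mo, Ch. 6], a nonconstant holomorphic map to a Siegel variety would lift to a totally geodesic embedding in Siegel space. Satake [Sa] showed that there is none.

Global perfectoidness, which is conditional in [HP], is not treated here; see [Pa].

### Quoted results

A *test ring* is a product $R=\prod C_i^+$ of open bounded valuation subrings of algebraically closed, spherically complete fields over $W$. It carries the $\pi$-adic topology for a pseudo-uniformizer $\pi=\varpi^\sharp$ with $\pi^p\mid p$. Test rings give a basis of the v-topology, so v-sheaves can be compared on them.

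To *shrink* $\pi$ means to replace it by a $p$-power root. Put $A=W(R^\flat)$ and $\bar R=\varinjlim_n R/\pi^{1/p^n}$. The ring $\bar R$ is perfect, and its étale covers split.

Besides Artin approximation [Ar], we use the following facts.

**(Q1)** The affine Deligne–Lusztig variety
$$X=\{g: g^{-1}b\sigma(g)\in L^+G\,\mu^\sigma(p)\,L^+G\}\subset LG/L^+G$$
is a separated perfect scheme, locally perfectly of finite type over $k$. Its points lift to $LG$ étale locally [Zh, BS, HV].

**(Q2)** On $\operatorname{Spa}A\setminus\{p=[\varpi]=0\}$ every $G$-torsor is trivial, and the ring of functions is $A$ ([Ke], [An]; see also [Gl]).

**(Q3)** The Frobenius-equivariant lift $\theta_\infty:A\to W(R)$ of $\theta:A\to R$ is surjective. Its kernel $K$ is $(p,[\varpi])$-adically complete.

Indeed, for $\mathcal O_C$ in characteristic zero the map is onto with kernel free of rank one [BMS, 3.23]. Passing to $C^+$ preserves surjectivity and the kernel. In characteristic $p$ the map is bijective. Now take products.

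**(Q4)** The functor to v-sheaves over $\operatorname{Spd}W$ is fully faithful on normal flat formal schemes locally formally of finite type [SW20, 18.4.1].

A few other standard results are stated where they are used.

## 2. Displays

Write $\sigma$ and $V$ for Frobenius and Verschiebung. For an ideal $J$, write $G(J)$ for the congruence subgroup.

Put $\delta=\dim G$ and $\mathfrak g=\operatorname{Lie}G$. Then $\mu$ gives a grading $\mathfrak g_W=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. Let $\mathrm{pr}$ be the projection to $\mathfrak g_{-1}$. Let $u:\mathbb G_a^d\hookrightarrow G_W$ be the subgroup with Lie algebra $\mathfrak g_{-1}$, and let $P_\mu$ be the parabolic with Lie algebra $\mathfrak g_0\oplus\mathfrak g_1$.

**Until §5 we assume:**

**(S)** All slopes of $\operatorname{Ad}(b)\sigma$ are greater than $-1$.

Let $R$ be a $W$-algebra, complete for a finitely generated ideal $\mathfrak j\ni p$. Let $H(W(R))\subset G(W(R))$ be the preimage of $P_\mu(R)$. Each of its elements is uniquely $\gamma\,u(y)$, with $\gamma\in P_\mu(W(R))$ and $y\in (VW(R))^d$. With $\sigma_1=V^{-1}$, put
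$$\Phi(\gamma\, u(y))=\sigma\big(\mu(p)\gamma\mu(p)^{-1}\big)\,u^\sigma(\sigma_1y).$$
This makes sense because conjugation by $\mu$ on $P_\mu$ extends from $\mathbb G_m$ to $\mathbb A^1$. The map $\Phi$ is a homomorphism, equal to $h\mapsto\sigma(\mu(p)h\mu(p)^{-1})$ after inverting $p$ [BP, §3.1].

A *pair* over $R$ consists of $U\in G(W(R))$ and a *framing* $g\in G(W(R/\mathfrak j)[1/p])$ with
$$g^{-1}b\sigma(g)=U\mu^\sigma(p).$$
The ring $W(R/\mathfrak j)[1/p]$ does not depend on the ideal of definition, because $p=V\sigma$ in characteristic $p$. The group $H(W(R))$ acts on pairs by
$$U\cdot h=h^{-1}U\Phi(h),\qquad g\cdot h=gh.$$

The operator $p\operatorname{Ad}(U\mu^\sigma(p))\sigma$ is integral and reduces to
$$\psi=\operatorname{Ad}(U)\circ\sigma\circ\mathrm{pr}\quad\text{on }\mathfrak g\otimes R/\mathfrak j.$$
By (S) it has positive slopes at every geometric point. Hence $\psi^\delta=0$ if $R/\mathfrak j$ is reduced. In general $\psi^\delta$ has nilpotent entries, so the semilinear map $\psi$ is nilpotent.

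### Deformations

A *family* is a pair $(U_P,g_P)$ over the completion $P$ of an étale $W[t_1,\dots,t_d]$-algebra along an ideal $I\ni p$.

Let $\mathfrak a$ be a $P/I$-module, viewed as a square-zero ring. Then $W(\mathfrak a)=\prod_{i\geq0}V^i[\mathfrak a]$ is killed by $\sigma$ and by $VW(P)$. Extend $\sigma_1$ to the shift on $W(\mathfrak a)$ that kills $[\mathfrak a]$. The operator
$$\Psi=\operatorname{Ad}(U_P)\circ\sigma_1\circ\mathrm{pr}\quad\text{on }\mathfrak g\otimes W(\mathfrak a)$$
is nilpotent, since its powers have the same matrices as those of $\psi$.

A $W$-derivation $\partial:P\to\mathfrak a$ changes $U_P$ into $(1+E_\partial)U_P$, with $E_\partial\in\mathfrak g\otimes W(\mathfrak a)$. Put
$$\kappa(\partial)=\mathrm{pr}\big((1-\Psi)^{-1}E_\partial\big)_0,$$
where the subscript denotes the zeroth Witt component. This is additive and functorial in $\mathfrak a$, so it is given by a $d\times d$ matrix over $P/I$. Call the family *versal* if this matrix is invertible.

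**Example 1.** Suppose $U_P\equiv u([t])U_0 \pmod{V^\delta}$ with $U_0\in G(W)$. Then $\kappa$ is the identity at any $k$-point where $t=0$. Indeed, there $E_\partial\equiv[\partial t]\pmod {V^\delta}$, while $\Psi[\partial t]=0$ and $\Psi^\delta=0$.

**Lemma 2.** *Let $(U_P,g_P)$ be versal and let $U\in G(W(R))$. Suppose $s_0:P/I\to R/\mathfrak j$ and $h_0\in H(W(R/\mathfrak j))$ satisfy $U\cdot h_0=s_0(U_P)$. Then they lift uniquely to $s:P\to R$ and $h\in H(W(R))$ with $U\cdot h=s(U_P)$.*

*Proof.* It suffices to lift from $R/\mathfrak j^n$ to $R/\mathfrak j^{n+1}$. Put $\mathfrak a=\mathfrak j^n/\mathfrak j^{n+1}$. Choose any lifts $s,h$ by smoothness, and write $U\cdot h=(1+E)s(U_P)$.

The other lifts are $s+\partial$ and $h(1+Y)$, where $Y\in\mathfrak g\otimes W(\mathfrak a)$ and $\mathrm{pr}(Y)_0=0$. They solve the problem exactly when
$$(1-\Psi)Y=E-E_\partial.$$
This determines $Y$ from $\partial$. The condition $\mathrm{pr}(Y)_0=0$ then reads $\kappa(\partial)=\mathrm{pr}((1-\Psi)^{-1}E)_0$, which has a unique solution. ∎

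We also need Newton's method. Embed $G$ in a general linear group, and that group in an affine space, over $\mathbb Z_p$. Let $f$ be a finite system of equations for $G$.

**Lemma 3.** *For each $c\ge0$ there is $c'\geq1$ with the following property. Let $D$ be $p$-torsion-free and $p$-adically complete, and let $J$ be a closed ideal. Suppose $y$ has coordinates in $p^{-c}D$ and $f(y)\in p^aJ$, with $a\geq2c'$. Then $y$ is congruent modulo $p^{a-c'}J$ to a point of $G(D[1/p])$.*

*Proof.* By smoothness, $\mathbb Q_p[y]/(f)^2\to\mathbb Q_p[y]/(f)$ has a ring section. So there is a polynomial map $\nu\equiv\mathrm{id}\pmod{(f)}$ with $f\circ\nu\in(f)^2$. The iterates of $y$ under $\nu$ converge quadratically to the required point. ∎

## 3. Shtukas are displays

Let $R$ be a test ring. A generator $\xi$ of $\ker\theta$ maps under $\theta_\infty$ to $V$ of a unit. By (Q3) we can rescale it so that $\theta_\infty(\xi)=V(1)$.

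Define $H(A)$ and $\Phi$ as in §2, with $\mu(\xi)$ in place of $\mu(p)$ and with $\sigma_1(\xi a)=\sigma(a)$. Then $\theta_\infty$ commutes with $\sigma_1$ and $\Phi$.

Let $D_\varpi$ be the $p$-adic completion of $A[\eta]$, where $\eta=[\varpi]/p$. Then $\Lambda=\varinjlim D_\varpi[1/p]$ is the ring of functions near infinity. We claim that
$$M(R)=\{(U,g)\in G(A)\times G(\Lambda): g^{-1}b\sigma(g)=U\sigma(\mu(\xi))\}/H(A).\tag{1}$$

The framing extends a shtuka across infinity. By (Q2), a framed shtuka is thus given by $F\in G(A[1/\xi])$ and $g_0\in G(\Lambda)$ with $g_0^{-1}b\sigma(g_0)=F$, up to $G(A)$.

Consider one factor $A_i=W(C_i^{\flat+})$. The Schubert cell of $\mu$ is a flag variety, so its $C_i$-points are $C_i^+$-points. Hence there is $a\in G(A_i)$ with
$$(a\mu(\xi))^{-1}F\in G(B_{dR}^+(C_i))\cap G(A_i[1/\xi])=G(A_i).$$
So we may assume $F=\mu(\xi)U$ with $U\in G(A)$. The changes of basis preserving this form are the $\mu(\xi)h\mu(\xi)^{-1}$ with $h\in H(A)$. Setting $g=g_0\mu(\xi)$ gives (1).

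Reducing $g$ gives a natural map $M(R)\to X(\bar R)$. Neither this map nor (1) uses (S).

**Lemma 4 (Dwork's trick).** *Put $D=D_\varpi$ and let $F\in G(D[1/p])$. Let $\bar D$ be either $A/[\varpi]$ or $W(R/\pi)$, regarded as a quotient of $D$ by $\eta\mapsto0$. Every solution of $g^{-1}b\sigma(g)=F$ in $G(\bar D[1/p])$ lifts uniquely to a solution in $G(D[1/p])$. The first case does not need (S).*

*Proof.* The kernel $J$ of $D\to\bar D$ is closed.

In the first case $J=\eta D$, so $\sigma^nJ\subset p^{p^n-1}J$. In the second case $J=\eta D+W(\varpi R^\flat)$. Since $\sigma([x]+Vy)=[x]^p+py$, we get $\sigma^nJ\subset p^nJ$.

Put $b_n=b\sigma(b)\cdots\sigma^{n-1}(b)$. The denominators of $\operatorname{Ad}(b_n)$ are at most $p^{\lambda n+O(1)}$, with $\lambda<1$ under (S). Suppose $e\in G(D[1/p])$ reduces to $1$. For large $n$,
$$b_n\sigma^n(e)b_n^{-1}=\exp\big(\operatorname{Ad}(b_n)\log\sigma^ne\big)\in G(p^{c_n}J),\qquad c_n\to\infty.\tag{2}$$
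Applied to $e=g'g^{-1}$ for two lifted solutions, this gives uniqueness.

For existence, lift the coordinates of a solution $\bar g$ and apply $\sigma^n$. For large $n$, Lemma 3 lifts $\sigma^n\bar g$ to $G(D[1/p])$. Using $\bar g=b\sigma(\bar g)F^{-1}$ repeatedly, we get a lift $g_0\in G(D[1/p])$ of $\bar g$. By (2) with $e=g_1g_0^{-1}$, the sequence $g_{i+1}=b\sigma(g_i)F^{-1}$ converges to a solution lifting $\bar g$. ∎

**Proposition 5.** *The map $\theta_\infty$ identifies $M(R)$, naturally in $R$, with the set of pairs over $R$ modulo $H(W(R))$.*

*Proof.* Lemma 4 matches the framings. The maps $G(A)\to G(W(R))$ and $H(A)\to H(W(R))$ are surjective with kernel $G(K)$. It remains to show that if $U\equiv U'\pmod K$, then $h\mapsto U\Phi(h)U'^{-1}$ has a fixed point in $G(K)$.

Put $\mathfrak m=(p,[\varpi])$ and filter $G(K)$ by the subgroups $G(\mathfrak m^nK)$. These are stable under $\Phi$. On $K$ we have $\sigma=\sigma(\xi)\sigma_1$, with $\sigma(\xi)\in\mathfrak m$. So $h\mapsto U\Phi(h)U^{-1}$ acts on each graded piece as $\operatorname{Ad}(U)\circ\sigma_1\circ\mathrm{pr}$.

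This operator is nilpotent, uniformly in $n$, because $\psi$ is nilpotent over $A/\mathfrak m=R/\pi$. Hence an iterate of our map is a contraction, and (Q3) gives the fixed point.

For naturality we check independence of $\xi$. Another choice is $v\xi$ with $\theta_\infty(\sigma v)=1$. It changes the resulting pair by the action of $\mu(\theta_\infty v)$. ∎

## 4. Charts

For an étale map $Z\to X$, define
$$M_Z(R)=M(R)\times_{X(\bar R)}Z(\bar R).$$
The framing of a family defines a map $\operatorname{Spec}(P/I)^{\rm perf}\to X$. A *chart* is a versal family for which this map is étale.

**Proposition 6.** *For a chart, with $Z=\operatorname{Spec}(P/I)^{\rm perf}$, the map $(\operatorname{Spf}P)(R)\to M_Z(R)$ is bijective for every test ring $R$. The pairs in its image have trivial stabilizers.*

*Proof.* The ring $W'=\varinjlim_n W(R/\pi^{1/p^n})$ is $p$-torsion-free. It satisfies $W'[1/p]=W(R/\pi)[1/p]$ and $W'/p^c=W(\bar R)/p^c$ for all $c$.

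Take a pair $(U,g)$ and a compatible point of $Z(\bar R)$. After shrinking $\pi$, that point lifts to $s_0:P/I\to R/\pi$. The element $h_0=g^{-1}s_0(g_P)$ is integral over $W(\bar R)$, so it lies in $G(W')$. Moreover,
$$\sigma(\mu(p)h_0\mu(p)^{-1})=U^{-1}h_0\,s_0(U_P)$$
is integral, so $h_0$ reduces into $P_\mu(\bar R)$. After shrinking $\pi$ again, $h_0$ lies in $H(W(R/\pi))$ and $U\cdot h_0=s_0(U_P)$. Lemma 2 now gives surjectivity.

Suppose $s,s'$ give the same point of $Z(\bar R)$ and $s(U_P,g_P)\cdot h=s'(U_P,g_P)$. After shrinking $\pi$ we have $s\equiv s'\pmod\pi$. The framings then force $h=1$ in $G(W')$, hence in $G(W(R/\pi))$ after shrinking further. Uniqueness in Lemma 2 gives $s=s'$ and $h=1$. ∎

The scheme $X$ is perfect, and the task is to find the right finite-type model of it. Locally, this model is generated by high Frobenius powers together with the deformation coordinates.

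**Proposition 7.** *Every $x\in X(k)$ lies in the image of a chart.*

*Proof.* We repeatedly use that $p^jW(O^{1/p^j})=V^jW(O)$ for a reduced $k$-algebra $O$.

**Step 1: a pair over some finite-type model.** By (Q1), $x$ has an étale neighbourhood $\operatorname{Spec}O^{\rm perf}\to X$ given by a pair $(U,g)$ over $O^{\rm perf}$, with $O$ reduced and of finite type over $k$.

The union of the rings $W(O^{1/p^i})$ is $p$-adically dense in $W(O^{\rm perf})$. Approximate the coordinates of $g$, enlarge $i$, and apply Lemma 3 with $D=J=W(O^{1/p^i})$. This gives $g'\in G(W(O^{1/p^i})[1/p])$ with $g^{-1}g'\in G(pW(O^{\rm perf}))$.

So $g'$ is the framing of an equivalent pair $(U',g')$. The entries of $U'$ lie in $W(O^{\rm perf})\cap W(O^{1/p^i})[1/p]$, hence in $W(O^{1/p^{i'}})$ for some $i'$. Renaming, we may assume that $(U,g)$ is a pair over $O$.

**Step 2: formal coordinates.** Let $\hat O$ be the completed local ring at $x$; it is reduced. Put $U_0=U(x)$. Apply Example 1 and Lemma 2 to the family $(u([t])U_0,g(x))$ over $W[[t]]$. We obtain $t_1,\dots,t_d$ in the maximal ideal of $\hat O$, and $h\in H(W(\hat O))$, with
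$$U\cdot h=u([t])U_0.\tag{3}$$

We claim that two local $k$-homomorphisms $f_1,f_2:\hat O\to k[[\varepsilon]]$ that agree on $t$ are equal. By (3), the element $e=f_1(gh)f_2(gh)^{-1}$ satisfies $e=b\sigma(e)b^{-1}$. Endomorphisms of an isocrystal do not change under extension of algebraically closed fields. So $e$ is constant, and setting $\varepsilon=0$ gives $e=1$. Thus $f_1$ and $f_2$ define the same point of $X$. Since the neighbourhood is étale, $f_1=f_2$.

Let $\hat B$ be the image of $k[[t]]$ in $\hat O$. By the claim, $\hat O/(t)$ has no nonconstant arc, so $\hat O$ is finite over $\hat B$. Also by the claim, every arc of the complete local ring $\hat O\otimes_{\hat B}\hat O$ lies on the diagonal, so the diagonal ideal is nilpotent.

Therefore $\hat B\subset\hat O$ is a finite universal homeomorphism of reduced rings. Hence $\hat O^q\subset\hat B$ for some $q=p^m$.

Let $a_1,\dots,a_l\in O$ generate the maximal ideal of $x$. We have $a_i^q\in(t)\hat B$ and $\hat B=\hat B^q[t]$. So there are finite expressions
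$$a_i^q=\sum_{\alpha\neq0}c_{i\alpha}^q\,t^\alpha,\qquad c_{i\alpha}\in\hat O.\tag{4}$$

**Step 3: algebraic coordinates.** Put $j=(\delta+1)(m+2)$ and $n=j+\delta$. Equation (3) modulo $V^n$, together with (4), is a finite polynomial system over $O$. Its unknowns are $t$, the $c_{i\alpha}$, and a truncation of $h$.

By Artin approximation it has a solution with $t(x)=0$ in an étale neighbourhood of $x$. Rename this neighbourhood $\operatorname{Spec}O$. Lift the truncated $h$ by smoothness and let it act on $(U,g)$. We now have
$$U=eU_1,\qquad U_1=u([t])U_0,\qquad e\in G(V^nW(O)).$$

Define
$$B=O^q[t_1,\dots,t_d]\subset O.$$
Then $B^{\rm perf}=O^{\rm perf}$ and $p^mW(O)\subset W(B)$. By (4), the $t_i$ generate the maximal ideal of the local ring $B_x$. So $\operatorname{Spec}B\to\mathbb A^d$ is unramified at $x$.

**Step 4: descent to $B$.** Put $\tau(e)=U_1\Phi(e)U_1^{-1}$. Then $(eU_1)\cdot e=\tau(e)U_1$, and $\tau$ lowers the $V$-adic order by at most one. So $U$ is equivalent to $e'U_1$, where
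$$e'=\tau^j(e)\in G(V^\delta W(O)).$$

We show that $e'$ is defined over $W(B)$. Put $F=U_1\mu^\sigma(p)$ and $F_j=F\sigma(F)\cdots\sigma^{j-1}(F)$. Then $e'=F_j\sigma^j(e)F_j^{-1}$, and
$$\sigma^j(e)\in G(p^jW(O))\subset G(p^{j-m}W(B)).$$

Since $\psi^\delta=0$ and $\sigma V=p$, the operator $(p\operatorname{Ad}(F)\sigma)^{\delta+1}$ maps $\mathfrak g\otimes W(B)$ into $p\,\mathfrak g\otimes W(B)$. Hence $\operatorname{Ad}(F_j)$ has entries in $p^{m+2-j}W(B)$. It follows that
$$e'=\exp\big(\operatorname{Ad}(F_j)\log\sigma^je\big)\in\exp\big(p^2\mathfrak g\otimes W(B)\big)\subset G(W(B)).$$

The framing descends too, because $W(O)[1/p]=W(B)[1/p]$. So we have a pair over $B$ inducing the same étale map to $X$.

**Step 5: thickening.** An unramified map is locally a closed immersion into an étale scheme. After localizing at $x$, the ring $B$ is therefore a quotient of an étale $W[t]$-algebra. Let $P$ be the completion of that algebra along the kernel.

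Lift $e'$ to $e_P\in G(V^\delta W(P))$ and put $U_P=e_P\,u([t])U_0$. With the framing from Step 4 this is a family. By Example 1, $\kappa$ is invertible at $x$. Localizing once more gives a chart. ∎

## 5. Removing condition (S)

Call an affine étale $Z\to X$ *good* if $M_Z\cong\operatorname{Spf}P$ on test rings, where $P$ is the completion of a smooth $W$-algebra along an ideal $I\ni p$ and $Z=\operatorname{Spec}(P/I)^{\rm perf}$. The isomorphism must be compatible with the maps to $Z(\bar R)$.

Under (S), §4 shows that good schemes cover $X$. We now prove this in general. We may assume $X\neq\emptyset$, since otherwise $M$ is empty.

### A Levi subgroup satisfying (S)

Take $\mu$ and the Newton point $\nu$ of $b$ dominant, with $b$ in the centralizer of $\nu$. Write $\bar\mu-\nu=\sum c_\alpha\alpha^\vee$ over the simple roots, with $c_\alpha\ge0$. Let $L$ be the standard Levi subgroup whose simple roots are those with $c_\alpha>0$ or $\langle\alpha,\nu\rangle=0$.

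Then $L$ contains the centralizer of $\nu$. Also $b$ and $\mu$ have the same class in the coinvariants $\pi_1(L)_\sigma$. Indeed, they agree rationally, and the kernel of $\pi_1(L)_\sigma\to\pi_1(G)_\sigma$ is torsion-free.

Under these two conditions, the Hodge–Newton decomposition [CKV, 2.5.4] says that the closed immersion $X^L\to X$ is bijective on $k$-points. Hence $X^L=X$.

If a simple root $\alpha$ of $L$ has $c_\alpha=0$, then $\langle\alpha,\nu\rangle=0$. This forces $c_\beta=0$ for every neighbour $\beta$ of $\alpha$. So on each component of the Dynkin diagram of $L$, either $\nu$ is trivial or all $c_\alpha$ are positive. In the second case the highest root $\vartheta$ satisfies $\langle\vartheta,\nu\rangle<\langle\vartheta,\bar\mu\rangle\le1$. Thus $(L,b)$ satisfies (S).

Let $N$ and $N'$ be generated by the negative, respectively positive, root groups outside $L$. Put $Q=N\rtimes L$, and note that $N'\subset P_\mu$. Let $u_N:\mathbb G_a^{d'}\to N_W$ be the part of $u$ lying in $N$.

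**Proposition 8.** *Let $(U_P,g_P)$ be a chart for $L$, with associated étale map $Z\to X$. Then $M_Z\cong\operatorname{Spf}P[[y_1,\dots,y_{d'}]]$. In particular $Z$ is good for $G$.*

*Proof.* For $\mathcal A=A$ or $W(R)$, let $\mathfrak b\subset\mathcal A$ be generated by the images of all $[\varpi^{1/p^n}]$. Put $Q_0(\mathcal A)=N(\mathfrak b)\rtimes L(\mathcal A)$.

The ring $\bar A=A/\mathfrak b$ is $p$-torsion-free, with $\bar A/p=\bar R$. By the first case of Lemma 4, the framings in (1) may be taken in $G(\bar A[1/p])$.

*Reduction to $Q_0$.* Take a point of $M_Z(R)$, represented by $(U,g)$. By formal smoothness of $P$ there is an $L$-point $(U_L,g_L)$ over the same point of $Z(\bar R)$. As in Proposition 6, $g^{-1}g_L$ lies in $G(\bar A)$ and reduces into $P_\mu(\bar R)$. It therefore lifts to $H(A)$. So we may assume $g=g_L$ over $\bar A[1/p]$ and $U\equiv U_L\pmod{[\varpi]}$.

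Suppose $U=h\gamma$ with $h\in N'([\varpi]^nA)$ and $\gamma\in Q(A)$. Then $U\cdot h=\gamma\Phi(h)$ lies in $Q$ modulo $[\varpi]^{pn}$. Iterating from $n=1$ puts $U$ in $Q_0(A)$.

An element $h$ relating two such representatives lies in $L$ modulo $\mathfrak b$, by the framings. It satisfies $h=U\Phi(h)U'^{-1}$, so the same estimate gives $h\in Q_0(A)$. Thus $M_Z(R)$ is computed by (1) with $U\in Q_0(A)$, framings in $L(\bar A[1/p])$, and the group $H\cap Q_0$.

*Passage to $W(R)$.* The map $Q_0(A)\to Q_0(W(R))$ is surjective, also on the intersections with $H$. Its kernel is $N(\mathfrak bK)\rtimes L(K)$, since $[\pi]$ is a nonzerodivisor in $W(R)$.

Any two lifts of an element are equivalent under this kernel. For the $L$-component this is the proof of Proposition 5. For the $N$-component the same fixed-point argument works, because $\Phi$ maps $N([\varpi]^nK)$ into $N([\varpi]^{pn}K)$. Lemma 4 for $L$ matches the framings. So we may replace $A$ by $W(R)$, naturally in $R$ as before.

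*Normal form.* By Proposition 6, the $L$-component is equivalent to $s(U_P,g_P)$ for a unique $s$, and in a unique way. It remains to solve
$$U\cdot h=u_N([y])\,s(U_P)$$
for a given $U\in N([\pi]W(R))\,s(U_P)$. We need a unique solution with $y\in(\pi R)^{d'}$ and $h\in H\cap N([\pi]W(R))$.

Repeat the proof of Lemma 2 with $\mathfrak a=\pi^nR/\pi^{n+1}R$. The errors now lie in
$$\operatorname{Lie}N\otimes\bigoplus_{p^i\le n}V^i[\mathfrak a].$$
Here $\Psi$ is nilpotent because it shifts a finite sum. Also $E_\partial=[\partial y]$, so $\kappa$ is the identity. The solution therefore exists and is unique. Letting $\pi$ shrink, we get all topologically nilpotent $y$. ∎

## 6. Proof of Theorem A

An affine étale scheme over a good $Z$ is good. Indeed, it lifts uniquely to an adic étale formal scheme over $\operatorname{Spf}P$, and $R$ is henselian along $\ker(R\to\bar R)$.

So every affine open $X_0\subset X$ has a good cover $Z\to X_0$, and $Z\times_{X_0}Z$ is good through either projection. By (Q4) these two formal structures agree. We obtain an adic étale groupoid $S_1\rightrightarrows S$ of affine formal schemes, representing
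$$M_{Z\times_{X_0}Z}\rightrightarrows M_Z.$$
It is an equivalence relation, because $S_1\to S\times S$ is unramified and injective on geometric points.

Reduce modulo the powers of the largest ideals of definition and take quotients. This gives a chain of nilpotent thickenings of algebraic spaces, each receiving an integral surjection from the affine scheme $X_0$. By Chevalley's criterion [Ry, Theorem 8.1], such spaces are affine.

Their colimit $S_0$ is an affine formal scheme with étale cover $S$. Hence it is formally smooth and formally of finite type over $W$. Since étale covers of $\bar R$ split,
$$S_0(R)=S(R)/S_1(R)=M_{X_0}(R).$$

By (Q4) the formal schemes $S_0$ glue as $X_0$ varies. Any point of $X(\bar R)$ lands in affine opens after $R$ is decomposed as a finite product. So the glued formal scheme represents $M$ on test rings, and hence as a v-sheaf. ∎

## 7. Proof of Theorem B

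Use the given representation to view $G_{\mathbb Q_p}$ as a matrix group. For $S$ affinoid perfectoid over $W[1/p]$, let $Y_S$ be the usual cover of the Fargues–Fontaine curve.

By [SW20, §23.3], $M_\infty(S)$ is the set of modifications of type $\mu$ from $\mathcal E_b$ to the trivial $G$-bundle. The weights of $\mu$ are nonnegative, so these modifications have no poles. They are the matrices $\beta$ over $\mathcal O(Y_S)$ with
$$\sigma(\beta)=\beta b\tag{5}$$
that lie in $G$ away from the Frobenius translates of the leg and have type $\mu$ at the leg.

**An ambient perfectoid space.** The determinant of $\beta$ is a point of the analogous space $\mathcal T$ for $\mathbb G_m$ and the weight $w=\langle\det,\mu\rangle>0$. This space trivializes $\mathbb Q_p(\pm w)$. It is a disjoint union of adic spectra of finite-index subfields of the completed cyclotomic extension of $W[1/p]$, so it is perfectoid.

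Let $\mathcal B$ be the sheaf of all matrices satisfying (5). It is a product of Banach–Colmez spaces $H^0(\mathcal O(\lambda))$ with $0\le\lambda\le1$. Each factor is $\underline{\mathbb Q_p}$ or, over a perfectoid base, a perfectoid open polydisc [FS, II.2.5]. Hence $\mathcal T\times\mathcal B$ is perfectoid.

Inside it, $M_\infty$ is defined by three conditions:

1. $\det\beta$ is the given point of $\mathcal T$.
2. $\beta$ satisfies the equations of the Zariski closure of $G$ in the space of matrices.
3. $\beta$ has type $\mu$ at the leg.

Condition 1 makes $\beta$ invertible away from the translates of the leg. Condition 2 then makes it $G$-valued there.

**Imposing the conditions.** The zero locus of a function $f$ on an affinoid perfectoid space over $\mathbb Q_p$ is the limit of the rational subsets $\{|f|\le|p|^n\}$. So it is affinoid perfectoid.

Apply this to successive leading coefficients and take limits. It follows that countably many conditions of the form $f\in\xi^aB_{dR}^+$ or $f=0$, with $f\in B_{dR}$, also define an affinoid perfectoid subspace.

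A function on $Y_S$ vanishes exactly when its expansion at the leg does. This can be checked at geometric points of $S$, where the curve is connected. So conditions 1 and 2 are of the above form.

Next require that, in each irreducible representation of $G_{W[1/p]}$, the entries of $\beta$ lie in $\xi^aB_{dR}^+$, where $a$ is the lowest weight of $\mu$. These conditions are again of the above form. They say that the type of $\beta$ lies in the convex hull of the Weyl orbit of $\mu$.

Only finitely many dominant types lie in this hull, and $\mu$ is maximal among them. Schubert varieties are closed [SW20, 19.2.3], so condition 3 is open on this locus. Thus $M_\infty$ is an open subspace of a perfectoid space. ∎
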